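\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\crit}{\operatorname{cr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title[Embeddings of optimal critical radius]{Random waves and embeddings of optimal critical radius in a fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the critical radius of embeddings of Riemannian manifolds into a Euclidean space of fixed dimension. Our first main result is that a closed $d$-manifold of bounded geometry and volume $V$ embeds into a ball of bounded radius in $\R^N$, $N\geq 2d+1$, with critical radius at least $cV^{-1/(N-d)}$. The embedding changes lengths by a bounded factor, and it can be made isometric when $N\geq N_0(d)$. The order is optimal for such embeddings. This removes the logarithmic loss from the Gromov--Guth extension of the Kolmogorov--Barzdin theorem, and we do the same for simplicial complexes. Our second main result is that, in the same ranges of $N$, a manifold of bounded geometry with volume growth $O(r^\rho)$ has such an embedding into $\R^N$, with positive critical radius, as soon as $N>\rho$. This condition cannot be relaxed to $N\geq\rho$.
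\end{abstract}

\maketitle

\section{Introduction}

The theorems of Whitney and Nash place every Riemannian manifold in a Euclidean space whose dimension depends only on that of the manifold. They do not say how close the image comes to intersecting itself. This is measured by the critical radius, or reach, which is the radius of the largest embedded normal tube.

When the ambient dimension is free to grow, there is a universal answer. Let $(M,g)$ be a closed $d$-dimensional manifold, let $\varphi_1,\dots,\varphi_{k_\lambda}$ be its orthonormal Laplace eigenfunctions of frequency at most $\lambda$, and put $K_\lambda(x,y)=\sum_j\varphi_j(x)\varphi_j(y)$. Feng, Yao and Adler \cite{FYA} proved that the critical radius of
\begin{equation}\label{ilambda}
i_\lambda(x)=K_\lambda(x,x)^{-1/2}\big(\varphi_1(x),\dots,\varphi_{k_\lambda}(x)\big)\in S^{k_\lambda-1}
\end{equation}
tends, as $\lambda\to\infty$, to a positive number depending only on $d$. A related result for Gaussian random embeddings is in \cite{AKTW}.

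We are interested in what remains when the ambient dimension $N$ is fixed. There are two natural problems.
\begin{enumerate}
\item[(I)] How large a critical radius can be achieved, inside a ball of bounded radius in $\R^N$, for a closed manifold of bounded geometry and large volume $V$?
\item[(II)] For which $N$ does a given open manifold embed isometrically in $\R^N$ with positive critical radius?
\end{enumerate}

Problem (I) goes back to Kolmogorov and Barzdin \cite{KB}. They showed that a graph of bounded degree with $V$ vertices has an embedding of unit thickness in a ball of radius $CV^{1/2}$ in $\R^3$, and that this order is optimal. Gromov and Guth \cite{GG} extended the theorem to $d$-dimensional complexes in $\R^N$, $N\geq2d+1$. Their radius is $V^{1/(N-d)}$ times a power of $\log V$, which left open whether the exact order $V^{1/(N-d)}$ can be reached. The version for smooth manifolds, also with a power of $\log V$, was obtained in \cite{CDMW} and its appendix as the first step of the quantitative theory of cobordism. Maps of complexes with bounded overlap were studied further by Portnoy \cite{Po1,Po2}. The estimates in \cite{Po1} carry logarithms too. A form of our bounded overlap statement for finite complexes (Proposition \ref{endpoint}) may be contained in the thesis \cite{Po2}, and we claim no priority for that step.

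Problem (II) was considered by Petrunin \cite{Pe}. He showed that, for manifolds of bounded geometry, uniformly polynomial volume growth is what is needed for an embedding in \emph{some} dimension. The discrete counterpart is the problem of Levin and of Linial, London and Rabinovich \cite{LLR} on placing a graph of growth $r^\rho$ in a grid. Krauthgamer and Lee \cite{KL} obtained injective contractions into $(\Z^N,\ell^\infty)$ with $N=O(\rho\log\rho)$, and Bernshteyn and Yu \cite{BY} obtained coarse embeddings with $N=O(\rho)$. Comparing volumes only forces $N\geq\rho$.

We obtain the order $V^{-1/(N-d)}$ in (I), even for isometric embeddings, and the threshold $N>\rho$ in (II). Our kernel map is modeled on that of \cite{FYA}. A kernel, normalized as in \eqref{ilambda}, maps a space into a unit sphere with local bounds that do not see the size of the space, and random waves are the linear functionals of this map. The critical radius is a two-point ratio, which is estimated separately near the diagonal and away from it. We replace the spectral kernel by one of finite range, and add up $N$ random waves at each of a sequence of wavelengths. Because of the normalization, every point is displaced according to exactly the same law. Consequently no step increases the expected density of the image, and this is why no logarithm is lost.

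Several other ingredients are borrowed. The local lemma is applied scale by scale in \cite{KL,NN}, and its iteration with summable losses is due to Leighton, Maggs and Rao \cite{LMR}. Passing from bounded overlap to thickness by a local perturbation follows \cite{GG,CDMW}. The isometric correction uses the methods of Nash \cite{Na} and G\"unther \cite{Gu}.

Section \ref{results} contains the definitions and the main results, and Section \ref{tools} recalls two probabilistic tools. Section \ref{waves} carries out the construction with random waves. Sections \ref{local} and \ref{radius} treat the local geometry and the critical radius of the embedding. Section \ref{sharp} proves that the results are sharp.

\section{Main results}\label{results}

Manifolds are smooth, connected, complete and without boundary. We say that $(M,g)$ has \emph{bounded geometry} if its injectivity radius is at least $1$ and its curvature tensor satisfies $|\nabla^jR_g|\leq b_j$ for all $j\geq0$. The letters $c,C$, and the words ``constant'' and ``bounded'', refer to positive quantities that depend only on $d$, $N$, the $b_j$, and the constants in the hypotheses. They never depend on the volume or on the number of points of the space. We write $g_E$ for the Euclidean metric. All cubes have sides parallel to the axes.

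\subsection{A deterministic map}
Let $X$ be a finite metric space, let $L>0$, and let $\chi$ be the largest cardinality of a closed ball of radius $L$ in $X$. For $v,x,y\in X$ put
$$
\varphi_v(x)=\max\Big\{(2\chi)^{-2\dist(x,v)/L}-\frac1{2\chi},\,0\Big\},\qquad K_L(x,y)=\sum_{v\in X}\varphi_v(x)\varphi_v(y).
$$
Our substitute for \eqref{ilambda} at wavelength $L$ is
\begin{equation}\label{iL}
i_L(x)=K_L(x,x)^{-1/2}\big(\varphi_v(x)\big)_{v\in X}.
\end{equation}
It takes values in the unit sphere of $\R^X$. Given independent standard Gaussian vectors $\xi_v\in\R^N$, the associated \emph{random wave} is
\begin{equation}\label{wave}
\Psi_L(x)=\sum_{v\in X}i_L(x)_v\,\xi_v .
\end{equation}
Each $\Psi_L(x)$ is a standard Gaussian vector, and it involves only those $\xi_v$ with $\dist(x,v)<L/2$.

\subsection{Critical radius}
For a proper smooth embedding $F:M\to\R^N$ set
\begin{equation}\label{critical}
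\crit(F)=\inf_{x\neq y}\frac{\|F(x)-F(y)\|^2}{2\|\mathcal P_y^\perp(F(x)-F(y))\|},
\end{equation}
where $\mathcal P_y^\perp$ is the orthogonal projection onto the normal space at $F(y)$. By \cite[Theorem 4.18]{Fe} this is the reach of $F(M)$. In particular, the normal exponential map is injective on vectors shorter than $\crit(F)$, and all principal curvatures are at most $1/\crit(F)$ in absolute value. We consider embeddings with
\begin{equation}\label{bilip}
K^{-1}g\leq F^*g_E\leq Kg .
\end{equation}
The case $K=1$ is that of isometric embeddings.

\subsection{Main results}
Below, $N_0(d)\geq 2d+1$ is an integer that depends only on $d$. It is defined in \eqref{N0}, and we have not tried to minimize it. Our first result answers Problem (I).

\begin{thm}\label{closed}
Let $N\geq2d+1$, and let $(M,g)$ be a closed $d$-manifold of bounded geometry and volume $V$.
\begin{enumerate}
\item[(a)] There is a smooth embedding $F$ of $M$ into a ball of radius $C$ in $\R^N$ which satisfies \eqref{bilip} with $K\leq C$, and
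$$\crit(F)\geq c\,V^{-1/(N-d)}.$$
If $N\geq N_0(d)$, then $F$ can be chosen isometric.
\item[(b)] If the first nonzero eigenvalue of $-\Delta_g$ is at least $\mu>0$, then every embedding $F:M\to\R^N$ satisfying \eqref{bilip} has
$$\min\{\crit(F),1\}\leq C(d,N,K,\mu)\,V^{-1/(N-d)}.$$
\end{enumerate}
\end{thm}

For each $d\geq2$ there are manifolds as in (b) with fixed $\mu$ and $b_j$ and with $V\to\infty$. One can take covers of a genus two surface whose Schreier graphs are expanders \cite{Br}, multiplied by a fixed torus. So the order in (a) is optimal among embeddings satisfying \eqref{bilip}.

We turn to Problem (II).

\begin{thm}\label{open}
Let $N\geq2d+1$, and let $(M,g)$ be a $d$-manifold of bounded geometry.
\begin{enumerate}
\item[(a)] Suppose that
\begin{equation}\label{volgrowth}
\vol B(x,r)\leq A\,r^N(\log r)^{-4N-6}\qquad(x\in M,\ r\geq2).
\end{equation}
Then there is a proper smooth embedding $F:M\to\R^N$ which satisfies \eqref{bilip} with $K\leq C$, and $\crit(F)\geq c$. If $N\geq N_0(d)$, then $F$ can be chosen isometric.
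\item[(b)] If a proper embedding $F:M\to\R^N$ satisfies \eqref{bilip} for some $K$ and has $\crit(F)>0$, then $\sup_x\vol B(x,r)=O(r^N)$ as $r\to\infty$. For $d\geq2$ this necessary condition is not sufficient.
\end{enumerate}
\end{thm}

Thus the obstruction given by volume is the only one, up to a logarithmic factor which cannot be dropped altogether. Let $\rho(M)$ be the infimum of those $\rho$ for which $\sup_x\vol B(x,r)=O(r^\rho)$. Let $N(M)$ be the least dimension in which $M$ has a proper isometric embedding of positive critical radius. Theorem \ref{open} has the following immediate consequence.

\begin{cor}
If $M$ has bounded geometry and $N_0(d)\leq\rho(M)<\infty$, then
$$\lceil\rho(M)\rceil\leq N(M)\leq\lfloor\rho(M)\rfloor+1.$$
In particular, $N(M)=\lceil\rho(M)\rceil$ whenever $\rho(M)$ is not an integer.
\end{cor}

For the assertions that do not involve exact isometry, bounds on the sectional curvature and the injectivity radius suffice, since the metric can first be smoothed by a uniformly bi-Lipschitz change \cite{Shi}. For isometric embeddings these two bounds alone do not control the second fundamental form \cite{Ch}.

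The same construction settles the two discrete problems. Following \cite{GG}, an embedding of a simplicial complex has \emph{combinatorial thickness} at least $1$ if the images of any two disjoint simplices are at distance at least $1$.

\begin{thm}\label{complex}
Let $N\geq2d+1$, and let $Y$ be a $d$-dimensional simplicial complex with $V$ vertices, each lying in at most $\ell$ simplices. Then $Y$ has a piecewise linear embedding of combinatorial thickness at least $1$ into a ball of radius $C(N,\ell)V^{1/(N-d)}$ in $\R^N$. For a suitable $\ell=\ell(d)$ this order cannot be improved.
\end{thm}

\begin{thm}\label{graph}
Let $N\geq1$, and let $G$ be a connected graph whose balls of radius $r\geq2$ have at most $A\,r^N(\log r)^{-4N-6}$ vertices. Then there is an injective $C(N,A)$-Lipschitz map from the vertices of $G$ to $\Z^N$. In particular, a graph of uniform growth $O(r^\rho)$ has an injective Lipschitz map to $\Z^{\lfloor\rho\rfloor+1}$.
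\end{thm}

The improvement over \cite{KL,BY} is in the dimension. We do not assert that the map in Theorem \ref{graph} is a contraction or a coarse embedding.

\section{Two probabilistic tools}\label{tools}

The first tool is the Lov\'asz local lemma \cite[Chapter 5]{AS}.

\begin{lem}\label{lll}
Consider finitely many events, each determined by finitely many members of a family of independent random variables. Suppose that each event has probability at most $p$ and shares a variable with at most $k$ others. If $ep(k+1)\leq1$, then with positive probability none of the events occurs.
\end{lem}

If the variables take values in compact sets and the events are open, then by compactness there is an outcome avoiding all events even when there are countably many. We use this on noncompact manifolds without further comment.

The second tool is a Chernoff bound for partly dependent variables. The argument is that of Janson \cite{J}.

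\begin{lem}\label{chernoff}
Let $S$ be a finite sum of indicator variables which can be divided into at most $\chi$ classes, each consisting of independent variables. If $\E S\leq\mu$ and $0<\delta\leq1$, then
$$\PP\{S>(1+\delta)\mu\}\leq\exp\big(-\delta^2\mu/(3\chi)\big).$$
\end{lem}

\begin{proof}
Let $S_j$ be the sum over the $j$-th class. H\"older's inequality gives
$$\E(1+\delta)^{S/\chi}\leq\prod_j\big(\E(1+\delta)^{S_j}\big)^{1/\chi}\leq\prod_je^{\delta\E S_j/\chi}\leq e^{\delta\mu/\chi}.$$
Now apply Markov's inequality and $(1+\delta)\log(1+\delta)-\delta\geq\delta^2/3$.
\end{proof}

\section{Spreading by random waves}\label{waves}

For a map $f$ from a countable set to $\R^N$, define its \emph{density at scale $a$} by
$$D_a(f)=a^{-N}\sup_{y\in\R^N}\#f^{-1}\big(y+[0,a]^N\big).$$
We call $f$ \emph{sparse} if $D_1(f)\leq C$. In this section we construct sparse maps with bounded Lipschitz constant.

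\subsection{Estimates for a single wavelength}

\begin{lem}\label{kernel}
The map \eqref{iL} satisfies
$$\|i_L(x)-i_L(y)\|\leq 8L^{-1}\log(2\chi)\dist(x,y).$$
\end{lem}

\begin{proof}
Put $\kappa=2L^{-1}\log(2\chi)$ and $\varphi(x)=(\varphi_v(x))_v$. On its support, $\varphi_v(x)+(2\chi)^{-1}=e^{-\kappa\dist(x,v)}$. Hence
$$|\varphi_v(x)-\varphi_v(y)|\leq\kappa\dist(x,y)\Big(\varphi_v(x)+\varphi_v(y)+\frac1{2\chi}\Big).$$
The left side vanishes for all but at most $2\chi$ indices $v$. Also $\|\varphi(x)\|\geq\varphi_x(x)\geq1/2$. It follows that
$$\|\varphi(x)-\varphi(y)\|\leq2\kappa\dist(x,y)\big(\|\varphi(x)\|+\|\varphi(y)\|\big).$$
Nonzero Euclidean vectors satisfy $\big\|\frac z{\|z\|}-\frac{z'}{\|z'\|}\big\|\leq\frac{2\|z-z'\|}{\|z\|+\|z'\|}$, and the lemma follows.
\end{proof}

The next lemma is the main step. It halves the scale at which the density is controlled, at a cost that is summable over dyadic scales. The growth condition we need is
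\begin{equation}\label{growth}
\#B(x,r)\leq A\,r^N(\log r)^{-4N-6}\qquad(x\in X).
\end{equation}

\begin{lem}\label{step}
Given $N$, $A$ and $\bar D$, there is $a_0\geq4$ with the following property. Let $a\geq a_0$, and let $X$ be a finite metric space satisfying \eqref{growth} for $r=a\log^4a$. Let $f:X\to\R^N$ satisfy $D_a(f)\leq D$, where $1\leq D\leq\bar D$. Then there is $U:X\to[0,a]^N$ with
\begin{align}
\Lip(U)&\leq C\log^{-2}a,\label{steplip}\\
D_{a/2}(f+U)&\leq(1+\log^{-2}a)(1+2/a)^ND.\label{stepdens}
\end{align}
\end{lem}

\begin{proof}
Take $L=a\log^4a$. Since $L\geq a$, \eqref{growth} gives
\begin{equation}\label{chi}
\chi\leq A\,a^N\log^{-6}a .
\end{equation}
Let $\phi$ be the standard normal distribution function, applied to each coordinate, and set
$$U(x)=a\,\phi(\Psi_L(x)).$$
Because $\|i_L(x)\|=1$, every $U(x)$ is uniformly distributed on $[0,a]^N$. We exclude two kinds of events.

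For $z\in\Z^N$ let $Q_z=z+[0,a/2+1]^N$ and $S_z=\#(f+U)^{-1}(Q_z)$. Then
$$\E S_z=a^{-N}\int_{Q_z}\#f^{-1}\big(y-[0,a]^N\big)\,\mathrm dy\leq D(a/2+1)^N=:\mu.$$
Let $\delta=\log^{-2}a$, and let $E_z$ be the event $S_z>(1+\delta)\mu$. A greedy coloring divides $X$ into at most $\chi$ classes, within each of which all distances exceed $L$. The variables $U(x)$ in one class are independent. By Lemma \ref{chernoff} and \eqref{chi},
$$\PP(E_z)\leq\exp\Big(-\frac{\log^2a}{3\cdot2^NA}\Big).$$

For $x\in X$ let $E'_x$ be the event that
$$\|\Psi_L(x)-\Psi_L(y)\|>\|i_L(x)-i_L(y)\|\log a\quad\text{for some }y\in B(x,L).$$
The difference $\Psi_L(x)-\Psi_L(y)$ is $\|i_L(x)-i_L(y)\|$ times a standard Gaussian vector. Therefore
$$\PP(E'_x)\leq2N\chi\exp\Big(-\frac{\log^2a}{2N}\Big).$$

We now count dependencies. The event $E_z$ involves $\Psi_L(x)$ only when $f(x)\in z+[-a,a]^N$, which holds for at most $2^NDa^N$ points $x$. The event $E'_x$ involves at most $\chi$ values of $\Psi_L$. Conversely, a given value $\Psi_L(x)$ enters at most $(2a+1)^N+\chi$ events. Each value involves at most $\chi$ of the variables $\xi_v$, and each $\xi_v$ enters at most $\chi$ values. So every event shares a variable with at most $Ca^{4N}$ others, and only finitely many events are nonempty. Both probability bounds decay faster than every power of $a$. For $a\geq a_0$, Lemma \ref{lll} gives an outcome in which no event occurs.

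Every cube of side $a/2$ lies in some $Q_z$, which proves \eqref{stepdens}. If $\dist(x,y)\leq L$, then Lemma \ref{kernel} and $\Lip(\phi)\leq1$ give
$$\|U(x)-U(y)\|\leq\frac{8a\log a\,\log(2\chi)}{L}\dist(x,y)\leq C\log^{-2}a\,\dist(x,y).$$
If $\dist(x,y)>L$, then $\|U(x)-U(y)\|\leq\sqrt N a\leq\sqrt N\log^{-4}a\,\dist(x,y)$. This proves \eqref{steplip}.
\end{proof}

\subsection{Summing over wavelengths}

\begin{prop}\label{spread}
Let $a\geq4$ be a power of $2$, and let $X$ be a finite metric space satisfying \eqref{growth} for $2\leq r\leq a\log^4a$. If $f:X\to\R^N$ has $D_a(f)\leq D$, where $D\geq1$, then there is $f':X\to\R^N$ with
$$\|f'-f\|_\infty\leq2\sqrt N a,\qquad\Lip(f'-f)\leq C,\qquad D_1(f')\leq C.$$
Here $C$ depends only on $N$, $A$ and $D$.
\end{prop}

\begin{proof}
The product
$$\bar D=D\prod_{j\geq2}\big(1+(j\log2)^{-2}\big)\big(1+2^{1-j}\big)^N$$
converges. Let $a_0$ be given by Lemma \ref{step} for this $\bar D$. Apply that lemma successively at the scales $a,a/2,a/4,\dots$, as long as the scale is at least $a_0$. By \eqref{stepdens} the density bound never exceeds $\bar D$, so each application is legitimate. We end with a map $f'$ and a scale $a_*\in[2,a_0)$ such that $D_{a_*}(f')\leq\bar D$. Hence $D_1(f')\leq\bar Da_0^N$. The displacements form a geometric series, and by \eqref{steplip} their Lipschitz constants add up to at most $C\sum_j j^{-2}$.
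\end{proof}

\begin{cor}\label{infinite}
A metric space $X$ satisfying \eqref{growth} for all $r\geq2$ has a sparse $C$-Lipschitz map to $\R^N$, with constants depending only on $N$ and $A$.
\end{cor}

\begin{proof}
Fix $o\in X$. Each ball $X_k=B(o,k)$ is finite and inherits \eqref{growth}. Apply Proposition \ref{spread} to $X_k$, with $f=0$, $D=1$ and $a^N\geq\#X_k$. Translate the resulting map so that it vanishes at $o$. A subsequence of these maps converges pointwise. The limit keeps the Lipschitz bound and the bound on the number of points in each open unit cube, so it is sparse.
\end{proof}

\begin{proof}[Proof of Theorem \ref{graph}]
Let $f$ be given by Corollary \ref{infinite}, and let $\lfloor f\rfloor$ be its coordinatewise integer part. The fibers of $\lfloor f\rfloor$ have at most $m$ points, for a bounded integer $m$. Number the points of each fiber by $k(x)\in\{0,\dots,m-1\}$. Then $x\mapsto m\lfloor f(x)\rfloor+(k(x),0,\dots,0)$ is injective and $C$-Lipschitz.
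\end{proof}

\subsection{The longest wavelength}
In Problem (I) the total number of points is comparable to the volume of the available ball, so \eqref{growth} may fail at the largest scales. We treat these scales by one random map of the kind used in \cite{GG}.

\begin{prop}\label{endpoint}
Let $d<N$ and $R,A\geq1$. Let $X$ be a metric space with $\#X\leq AR^N$ and $\#B(x,r)\leq Ar^d$ for $1\leq r\leq R$. Suppose that $X$ carries a partition of unity $(\theta_v)$ by $(A/R)$-Lipschitz functions. Suppose also that each $\theta_v$ is nonzero at no more than $AR^d$ points, and that at most $A$ of them are nonzero at any point. Then $X$ has a sparse $C$-Lipschitz map into a ball of radius $CR$ in $\R^N$. The constants depend only on $N$ and $A$.
\end{prop}

\begin{proof}
For bounded $R$ the zero map will do, so let $R$ be large. Choose $y_v$ independently and uniformly in $[0,R]^N$, and put $f=\sum_v\theta_vy_v$. This map is $2A^2\sqrt N$-Lipschitz. At each $x$ some $\theta_v(x)$ is at least $1/A$, so $f(x)$ has a probability density bounded by $(A/R)^N$. By greedy coloring, $X$ splits into at most $A^2R^d$ classes on each of which the values of $f$ are independent.

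Let $a$ be the largest power of $2$ with $a\log^4a\leq R$. Then $a\geq cR\log^{-4}R$, and hence $a^N\geq cR^{d+1/2}$. A cube of side $a$ receives on average at most $\mu=A^{N+1}a^N$ points. By Lemma \ref{chernoff}, it receives more than $2\mu$ points with probability at most $\exp(-c\sqrt R)$. At most $(R+2)^N$ cubes of the grid $a\Z^N$ meet $[0,R]^N$. So for some outcome each of them receives at most $2\mu$ points, and then $D_a(f)\leq(2A)^{N+1}$.

Since $d<N$, condition \eqref{growth} holds for $2\leq r\leq R$, with a larger constant. Proposition \ref{spread} completes the proof.
\end{proof}

\section{Local geometry of the embedding}\label{local}

Let $M$ have bounded geometry. Fix a small constant $s_0\leq1/10$. In the normal coordinates $x_p$ on $B(p,10s_0)$, the coefficients of $g$ then have bounded derivatives of all orders, and they are as close to $\delta_{ij}$ as we require in terms of $d$.

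For $s\leq s_0$, an \emph{$s$-net} is a maximal set of points at mutual distances at least $s$. The open balls $B_p=B(p,s)$ around its points cover $M$. We fix radial cutoffs $0\leq\beta_p\leq1$, equal to $1$ on $B_p$ and supported in $B(p,2s)$, whose derivatives are bounded in terms of $s$.

A smooth map or tensor is \emph{tame} if its covariant derivatives of each positive order are bounded. A $C$-Lipschitz map $M\to\R^N$ is \emph{sparse} if the preimages of unit cubes have bounded volume. For any fixed $s$, this is equivalent to sparseness of its restriction to an $s$-net. Sparse maps are proper. Sparseness is preserved by bounded perturbations and by multiplication with a positive constant.

\subsection{Uniform immersions}

\begin{lem}\label{immersion}
Let $N\geq2d$ and let $f:M\to\R^N$ be tame. There is a bounded tame map $w$ with $(f+w)^*g_E\geq cg$.
\end{lem}

\begin{proof}
Take an $s_0$-net and put $w=\sum_p\beta_pT_px_p$, where the $N\times d$ matrices $T_p$ have independent entries, uniform in $[-1,1]$. This map is bounded and tame, uniformly in the outcome. Let $E_p$ be the event that $\|\nabla_\zeta(f+w)\|<\delta$ for some unit tangent vector $\zeta$ over $B_p$.

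For fixed $\zeta$, the vector $\nabla_\zeta(f+w)$ is the sum of $T_p\nabla_\zeta x_p$ and a term independent of $T_p$. It therefore has a bounded probability density. It is also a $C$-Lipschitz function of $\zeta$, and the unit tangent bundle over $B_p$ has a $\delta$-dense subset of cardinality at most $C\delta^{1-2d}$. Hence $\PP(E_p)\leq C\delta^{N-2d+1}$. Each $E_p$ shares variables with a bounded number of the others, so Lemma \ref{lll} applies when $\delta$ is a small constant.
\end{proof}

\subsection{Isometric immersions}
A tame map $u:M\to\R^N$ is \emph{uniformly free} if the linear maps
$$\R^N\to T_x^*M\oplus S^2T_x^*M,\qquad z\mapsto(\nabla u\cdot z,\ \nabla^2u\cdot z),$$
have right inverses of bounded norm. The right inverse of least norm, denoted by $Z$, is then bounded and tame. Uniform freeness persists under tame perturbations with small first and second derivatives, and when further tame coordinates are adjoined.

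For a one-form $\Omega$ write $(\mathcal S\Omega)_{ij}=\nabla_i\Omega_j+\nabla_j\Omega_i$. The product rule gives
\begin{equation}\label{variation}
(u+v)^*g_E=u^*g_E+\mathcal S(\nabla u\cdot v)-2\nabla^2u\cdot v+v^*g_E.
\end{equation}
Let $\|\cdot\|_k$ denote the uniform H\"older norm $C^{k,1/2}$ on $M$. The next lemma is G\"unther's perturbation theorem \cite{Gu}. We include the proof because we need constants independent of the size of $M$.

\begin{lem}\label{gunther}
Let $u$ be tame and uniformly free, and let $h$ be a tame symmetric $2$-tensor with $\|h\|_3\leq c$. There is a tame map $v$ with $(u+v)^*g_E=u^*g_E+h$ and $\|v\|_3\leq C\|h\|_3$.
\end{lem}

\begin{proof}
Let $\Delta$ be the connection Laplacian. Its heat semigroup does not increase the supremum norm, so $(\Delta-1)^{-1}=-\int_0^\infty e^{-t}e^{t\Delta}\,\mathrm dt$ has norm at most $1$ on bounded tensors. Interior Schauder estimates on balls of radius $s_0$ give
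\begin{equation}\label{schauder}
\|W\|_3\leq C\big(\|(\Delta-1)W\|_1+\|W\|_\infty\big).
\end{equation}
Commuting derivatives, we find
$$(\Delta-1)(v^*g_E)=\mathcal S(\Delta v\cdot\nabla v)+\mathcal Q(v),$$
where $\mathcal Q(v)$ is quadratic in $(\nabla v,\nabla^2v)$ with bounded tame coefficients. Define
$$\Omega(v)=(\Delta-1)^{-1}(\Delta v\cdot\nabla v),\qquad\Theta(v)=v^*g_E-\mathcal S\Omega(v).$$
Then
\begin{equation}\label{system}
(\Delta-1)\Omega=\Delta v\cdot\nabla v,\qquad(\Delta-1)\Theta=\mathcal Q(v)-[\Delta,\mathcal S]\Omega .
\end{equation}
The commutator is an operator of first order with bounded tame coefficients. By \eqref{schauder}, $\Omega$ and $\Theta$ are therefore bounded quadratic maps for the norm $\|\cdot\|_3$. In view of \eqref{variation}, it is enough to solve
\begin{equation}\label{fixed}
v=Z\Big(-\Omega(v),\ \tfrac12\big(\Theta(v)-h\big)\Big).
\end{equation}
For small $\|h\|_3$, the right side is a contraction of the ball $\|v\|_3\leq C\|h\|_3$, so there is a solution in this ball.

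Substituting \eqref{fixed} into \eqref{system} gives a nonlinear system of second order for $(\Omega,\Theta)$, with bounded tame coefficients. The principal part of its linearization is $\Delta+O(\|v\|_3)$, so it is uniformly strongly elliptic. Interior Schauder estimates for the differentiated system bound all derivatives of $(\Omega,\Theta)$, and hence those of $v$.
\end{proof}

Put $m=d(d+1)/2$. An $s_0$-net can be colored with $J=J(d)$ colors so that points of one color are more than $4s_0$ apart. We define
\begin{equation}\label{N0}
N_0(d)=J(d+3m)+4d+1.
\end{equation}

\begin{lem}\label{nash}
Let $N\geq N_0(d)$ and let $f:M\to\R^N$ be tame. There are a constant $\eta\in(0,1]$ and a tame, uniformly free, isometric immersion $F_1:M\to\R^N$ such that $F_1-\eta f$ is bounded.
\end{lem}

\begin{proof}
We first treat $f=0$. For each color, sum the maps $\beta_p\cdot(x_p^i,\,x_p^ix_p^j)_{i\leq j}$, with values in $\R^{d+m}$, over the points $p$ of that color. The $J$ sums together form a bounded, tame, uniformly free map. Let $u_0$ be a small constant multiple of it.

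Choose linear forms $l_1,\dots,l_m$ on $\R^d$ whose squares are a basis of the quadratic forms and add up to the Euclidean form. Any basis of squares has the second property after a linear change of variables. On $B(p,2s_0)$ the tensor $g-u_0^*g_E$ is close to the Euclidean form in the coordinates $x_p$. So it equals $\sum_\alpha\gamma_{p,\alpha}^2\,(\mathrm d\,l_\alpha(x_p))^2$, with tame functions $1/2\leq\gamma_{p,\alpha}\leq2$. Put $a_{p,\alpha}=\gamma_{p,\alpha}\beta_p(\sum_{p'}\beta_{p'}^2)^{-1/2}$. For each color and each $\alpha$, form the complex function
$$\lambda^{-1}\sum_pa_{p,\alpha}\exp\big(\sqrt{-1}\,\lambda\,l_\alpha(x_p)\big),$$
where the sum runs over that color. The terms have disjoint supports. These functions form a map $w:M\to\R^{2Jm}$ with
$$w^*g_E=g-u_0^*g_E+\lambda^{-2}\sum_{p,\alpha}(\mathrm da_{p,\alpha})^2.$$
Fix a large constant $\lambda$, and apply Lemma \ref{gunther} to $u_0$ and $h=-\lambda^{-2}\sum(\mathrm da_{p,\alpha})^2$. With the resulting $v$, the map $u=(u_0+v,w)$ is bounded, tame, uniformly free and isometric. It takes values in $\R^{J(d+3m)}\subset\R^N$.

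Now let $f$ be any tame map. For small $\eta$, the map $u+\eta f$ is tame and uniformly free, with bounds independent of $\eta$. The tensor $h=g-(u+\eta f)^*g_E$ is tame, and $\|h\|_3\leq C\eta$. A second application of Lemma \ref{gunther} gives $F_1$.
\end{proof}

\section{Critical radius}\label{radius}

\subsection{Separation away from the diagonal}

\begin{lem}\label{separate}
Let $F_1:M\to\R^N$ be tame and sparse, let $q>2d$, and fix an $s$-net, where $s\leq s_0$ is a constant. For each point $p$ of the net, let $e_p$ be a tame map from $B(p,2s)$ to the linear isometric injections $\R^q\to\R^N$. Then for every $\varepsilon\in(0,1]$ there are $t_p\in[-1,1]^q$ such that
$$F_2=F_1+\varepsilon w,\qquad w=\sum_p\beta_pe_pt_p,$$
satisfies
$$\|F_2(x)-F_2(y)\|\geq c\,\varepsilon^{q/(q-2d)}\qquad\text{whenever }\dist(x,y)\geq4s.$$
The constant $c$ does not depend on $\varepsilon$.
\end{lem}

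\begin{proof}
Choose the $t_p$ independently and uniformly, and let $0<\tau\leq1$. Let $E_{p,p'}$ be the event that $\|F_2(x)-F_2(y)\|<\tau$ for some $(x,y)\in B_p\times B_{p'}$ with $\dist(x,y)\geq4s$.

For such a pair we have $\beta_p(x)=1$ and $\beta_p(y)=0$. Hence $F_2(x)-F_2(y)$ is the sum of $\varepsilon e_p(x)t_p$ and a term independent of $t_p$. The probability that its norm is below $C\tau$ is thus $O((\tau/\varepsilon)^q)$. The set of these pairs has a $\tau$-dense subset of cardinality at most $C\tau^{-2d}$, and $F_2$ is $C$-Lipschitz. Therefore
$$\PP(E_{p,p'})\leq C\tau^{q-2d}\varepsilon^{-q}.$$

The event $E_{p,p'}$ is empty unless $\|F_1(p)-F_1(p')\|\leq C$. Since $F_1$ is sparse, each $p$ has a bounded number of such partners $p'$. The event involves only the variables indexed by points within distance $3s$ of $p$ or $p'$. So each nonempty event shares variables with a bounded number of other nonempty events. Lemma \ref{lll} applies with $\tau=c\,\varepsilon^{q/(q-2d)}$.
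\end{proof}

\begin{prop}\label{thicken}
Let $N\geq2d+1$, let $X$ be an $s_0$-net in $M$, and let $f:X\to\R^N$ be sparse and $C$-Lipschitz. There is a proper smooth embedding $F:M\to\R^N$ which satisfies \eqref{bilip} with bounded $K$ and has $\crit(F)\geq c$. For some constant $\eta\in(0,1]$, the difference $F-\eta f$ is bounded on $X$. If $N\geq N_0(d)$, then $F$ can be chosen isometric.
\end{prop}

\begin{proof}
The map $\bar f=\sum_p\beta_pf(p)/\sum_p\beta_p$ is tame, because the values of $f$ at nearby points of $X$ differ by bounded amounts. It is at bounded distance from $f$ on $X$, and so it is sparse.

In the general case, let $F_1$ be obtained from $\bar f$ by Lemma \ref{immersion}, and put $\eta=1$. In the isometric case, let $F_1$ and $\eta$ be given by Lemma \ref{nash}. Either way $F_1$ is tame and sparse, and $F_1^*g_E\geq cg$. By Taylor's formula along minimizing geodesics, for all sufficiently small constants $s$,
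\begin{equation}\label{near}
\|F_1(x)-F_1(y)\|\geq c\dist(x,y)\qquad\text{if }\dist(x,y)\leq4s.
\end{equation}

In the general case we apply Lemma \ref{separate} with $q=N$ and $e_p$ the identity, and put $F=F_2$.

In the isometric case we take $q=4d+1$. Let $O_x$ be the span of the values of $\nabla F_1$ and $\nabla^2F_1$ at $x$. It has dimension $d+m\leq N-q$, and by uniform freeness the orthogonal projection onto $O_x$ is a tame function of $x$. Choose an orthonormal $q$-frame in $O_p^\perp$, project it to $O_x^\perp$, and orthonormalize. For small $s$ this defines tame frames $e_p$ on $B(p,2s)$. The map $w$ of Lemma \ref{separate} is then everywhere orthogonal to $O_x$, and \eqref{variation} gives
$$F_2^*g_E=g+\varepsilon^2w^*g_E.$$
For small $\varepsilon$, the map $F_2$ is tame and uniformly free, with bounds independent of $\varepsilon$. Lemma \ref{gunther} yields an isometric immersion $F=F_2+v$ with $\|v\|_3\leq C\varepsilon^2$. Since $q/(q-2d)<2$, this correction is negligible compared with the separation in Lemma \ref{separate}.

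In both cases $\|F-F_1\|_{C^2}\leq C\varepsilon$. We fix a small constant $\varepsilon$, so that \eqref{bilip} and \eqref{near} hold for $F$. It remains to estimate the ratio in \eqref{critical}.

{\bf Case 1:} $0<\dist(x,y)\leq4s$. By \eqref{near}, the numerator is at least $c\dist(x,y)^2$. The projection $\mathcal P_y^\perp$ annihilates the linear term of the Taylor expansion at $y$, so the denominator is at most $C\dist(x,y)^2$.

{\bf Case 2:} $\dist(x,y)\geq4s$. The ratio is at least $\frac12\|F(x)-F(y)\|$, which is bounded below by a positive constant.

These estimates also show that $F$ is injective. Being a proper immersion, it is an embedding, and $\crit(F)\geq c$.
\end{proof}

\subsection{Proof of Theorem \ref{closed}(a)}
Let $R=\max\{1,V^{1/(N-d)}\}$. Bounded geometry gives $V\geq c$, so $R\leq CV^{1/(N-d)}$. The manifold $M_R=(M,R^2g)$ has bounded geometry with the same $b_j$. Let $X$ be an $s_0$-net in $M_R$. By volume comparison,
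$$\#X\leq CR^dV\leq CR^N,\qquad\#\big(X\cap B(x,r)\big)\leq Cr^d\quad(1\leq r\leq R).$$
The cutoffs attached to an $s_0$-net of the original manifold $(M,g)$, divided by their sum, give a partition of unity on $X$ of the kind required in Proposition \ref{endpoint}. Hence $X$ has a sparse $C$-Lipschitz map into a ball of radius $CR$.

Proposition \ref{thicken} now gives an embedding of $M_R$ into a ball of radius $CR$, with critical radius at least $c$. It satisfies \eqref{bilip} for the metric $R^2g$, and it can be taken isometric if $N\geq N_0(d)$. Dividing it by $R$ proves the assertion.\qed

\subsection{Proof of Theorem \ref{open}(a)}
An $s_0$-net $X$ in $M$ has at most $C\vol B(x,r+1)$ points in $B(x,r)$. So \eqref{volgrowth} implies \eqref{growth} for all $r\geq2$, with a larger constant. Apply Corollary \ref{infinite}, and then Proposition \ref{thicken}.\qed

\subsection{The embedding in Theorem \ref{complex}}
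Let $R=\lceil V^{1/(N-d)}\rceil$, and let $\theta_v$ denote the barycentric coordinates on $Y$. Order the vertices, and let $Y_R$ be the $R$-fold edgewise subdivision \cite{EG}. Its vertex set $X$ consists of the points whose coordinates lie in $R^{-1}\Z$. The coordinates of adjacent vertices differ by at most $1/R$, and each vertex lies in a bounded number of simplices of $Y_R$. We give $X$ the metric
$$\dist(x,y)=(d+2)R\max_v|\theta_v(x)-\theta_v(y)|.$$
Every $x$ has a coordinate $\theta_v(x)\geq1/(d+1)$. For $r\leq R$, the ball $B(x,r)$ therefore lies in the at most $\ell$ simplices containing $v$. It follows that $\#B(x,r)\leq Cr^d$ for $1\leq r\leq R$. Also $\#X\leq CVR^d\leq CR^N$. Proposition \ref{endpoint}, with the partition of unity $(\theta_v)$, gives a sparse $C$-Lipschitz map $f$ of $X$ into a ball of radius $CR$.

Put $F(x)=f(x)+t_x$, where the $t_x$ are independent and uniform in $[0,1]^N$, and extend $F$ linearly over the simplices of $Y_R$. Their images have bounded diameter. For disjoint simplices $\sigma,\sigma'$ of $Y_R$, consider the event that $F(\sigma)$ and $F(\sigma')$ are at distance less than $\tau\leq1$. For fixed $y\in\sigma$ and $y'\in\sigma'$, the vector $F(y)-F(y')$ has probability density at most $(d+1)^N$. A $\tau$-dense subset of $\sigma\times\sigma'$, in the barycentric coordinates of these two simplices, shows that the event has probability at most $C\tau^{N-2d}$. Since $f$ is sparse, each nonempty event shares variables with a bounded number of other nonempty events. By Lemma \ref{lll}, for a small constant $\tau$ there is an outcome in which none occurs.

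This $F$ is injective. Indeed, suppose that $F(y)=F(y')$ with $y\neq y'$. In the barycentric coordinates of $Y_R$, normalize the positive and negative parts of $y-y'$. This gives two points that lie in disjoint simplices and have the same image, which is impossible. Finally, two disjoint simplices of $Y$ are covered by simplices of $Y_R$, and those in the first are disjoint from those in the second. So $F/\tau$ is the required embedding.\qed

\section{Tubes and sharpness}\label{sharp}

\subsection{The volume of a tube}
Let $F:M\to\R^N$ be a proper embedding satisfying \eqref{bilip}, and let $0<t\leq\crit(F)/2$. On normal vectors of length at most $t$, the normal exponential map is injective and has Jacobian at least $2^{-d}$. The tube of radius $t$ over $F(M)\cap B(y,r)$ lies in $B(y,r+t)$. Comparing volumes, we get
\begin{equation}\label{tube}
\vol F^{-1}(B(y,r))\leq C(d,N,K)\,t^{d-N}(r+t)^N .
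\end{equation}

\subsection{Proof of Theorem \ref{closed}(b)}
Let $y$ be the mean value of $F$. The Poincar\'e inequality gives
$$\int_M\|F-y\|^2\leq\mu^{-1}\int_M|\nabla F|^2\leq dKV/\mu.$$
So at least half of the volume of $M$ is mapped into the closed ball of radius $r=(2dK/\mu)^{1/2}$ around $y$. With $t=\frac12\min\{\crit(F),1\}$, inequality \eqref{tube} yields $V\leq C(d,N,K,\mu)\,t^{d-N}$, as claimed.\qed

\subsection{Proof of Theorem \ref{open}(b)}
Since $F(B(x,r))\subset B(F(x),\sqrt Kr)$, the growth bound follows from \eqref{tube}. The same inequality shows that $F$ is sparse.

For the last assertion we use Pansu's differentiation theorem, in the manner of Semmes \cite{Se}. Let $d\geq2$, so that $N\geq5$. Let $\Gamma$ be the product of the integer Heisenberg group and $\Z^{N-4}$. It is a cocompact lattice in the Carnot group $\mathbb G=\mathbb H\times\R^{N-4}$, in which Carnot--Carath\'eodory balls of radius $r$ have Haar measure proportional to $r^N$. The group $\Gamma$ is a quotient of the fundamental group of a closed surface of large genus. Let $M$ be the product of the corresponding cover and a flat $(d-2)$-torus, suitably scaled. Then $M$ has bounded geometry and $\sup_x\vol B(x,r)=O(r^N)$.

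Suppose that $M$ has an embedding as in the statement. Its restriction to an orbit is a sparse Lipschitz map on $\Gamma$. Extend this to a Lipschitz map $f:\mathbb G\to\R^N$, translated so as to vanish at the identity. The preimage of each cube $Q$ of side at least $1$ has Haar measure at most $C|Q|$. Let $\delta_k$ be the dilations of $\mathbb G$. A subsequence of $k^{-1}f\circ\delta_k$ converges locally uniformly to a Lipschitz map $f_\infty$. By Fatou's lemma, $f_\infty$ satisfies the same measure bound for all open cubes, of any size.

By \cite{Pa}, at almost every point $f_\infty$ is approximated on balls of radius $r$, up to an error $o(r)$, by a translate of a continuous homomorphism $\mathbb G\to\R^N$. Such a homomorphism factors through the abelianization $\R^{N-2}$. A small ball of radius $r$ around such a point is therefore mapped into the $o(r)$-neighborhood of an $(N-2)$-dimensional disc of radius $Cr$. This neighborhood is covered by open cubes of total volume $o(r^N)$, which contradicts the measure bound.\qed

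\subsection{The lower bound in Theorem \ref{complex}}
We combine the slicing argument of \cite{GG} with the following theorem of Evra and Kaufman \cite{EK}, which uses \cite{DKW}. For every $d$ there are $\ell$, $c>0$, and arbitrarily large pure $d$-complexes, with each vertex in at most $\ell$ simplices, having this property: under every continuous map to $\R^d$, some point lies in the images of at least a fraction $c$ of the $d$-simplices.

Suppose that such a complex, with $V$ vertices, is embedded with combinatorial thickness at least $1$ in a ball of radius $R$ in $\R^N$. Project to the first $d$ coordinates. Some affine $(N-d)$-plane then meets the images of at least $cV$ simplices. Since the degree is bounded, a fixed proportion of these simplices are pairwise disjoint. They provide at least $c'V$ points at mutual distances at least $1$ in an $(N-d)$-dimensional ball of radius at most $R$. Hence $R\geq c''V^{1/(N-d)}$ for large $V$.\qed

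\end{document}
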